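\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\supp{\operatorname{supp}}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\id{\operatorname{id}}
\def\eps{\varepsilon}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\E{\mathcal{E}}
\def\M{\mathcal{M}}
\def\Hh{\mathcal{H}^1}

\begin{document}

\title[Density and rectifiability]{A kernel that detects density detects rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the smooth odd kernels of homogeneity $-1$ in the plane whose singular integral can be bounded on a $1$-dimensional measure only if that measure is rectifiable. The criterion is a lower bound for the transform of an absolutely continuous measure in terms of its density alone. In particular, a kernel that admits any unrectifiable example admits one of zero lower density. A scale invariant form of the criterion characterizes the kernels that control the Cauchy transform. We verify it for every non-zero kernel with non-negative permutations.
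\end{abstract}

\maketitle

\section{Introduction}

By a \emph{kernel} we mean a function $K(re^{i\vartheta})=\Omega(\vartheta)/r$, where $\Omega:\R\to\C$ is smooth and $\Omega(\vartheta+\pi)=-\Omega(\vartheta)$. For a measure $\mu$ on $\C$, put
$$T\mu(x)=\int K(x-y)\,d\mu(y),\qquad M\mu(x)=\sup_{r>0}\frac{\mu(B(x,r))}{r}.$$
A finite measure is \emph{$1$-dimensional} if $M\mu$ is bounded and $\Hh(\supp\mu)<\infty$. It is \emph{rectifiable} if it vanishes outside countably many rectifiable curves. Jaye and Nazarov \cite{JN} asked which kernels have the following property:
\begin{equation}\tag{$*$}\begin{split}
&\textit{Every $1$-dimensional measure $\mu$ for which $T\mu$}\\
&\textit{is bounded on $\C\setminus\supp\mu$ is rectifiable.}
\end{split}\end{equation}
(They phrase rectifiability in terms of the closed support. We use the almost everywhere notion. Our counterexamples are unrectifiable in both senses.)

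The previous results concern explicit kernels. The Cauchy kernel has property $(*)$ by the theorem of David and L\'eger \cite{Leg}. Chousionis, Mateu, Prat and Tolsa \cite{CMPT} proved the same for $(\Re z)^{2n-1}/|z|^{2n}$. Chunaev \cite{Chu} and Chunaev, Mateu and Tolsa \cite{CMT1,CMT2} treated linear combinations of two such kernels in certain ranges of the coefficients, where they also obtained control of the Cauchy transform. These works build on Melnikov's permutations \cite{Mel},
\begin{multline*}
p(x,y,z)=\langle K(x-y),K(x-z)\rangle\\+\langle K(y-x),K(y-z)\rangle+\langle K(z-x),K(z-y)\rangle,
\end{multline*}
where $\langle a,b\rangle=\Re(a\bar b)$. For the Cauchy kernel, $2p$ is the square of the Menger curvature.

In the other direction, Huovinen \cite{Huo} found a kernel without property $(*)$, using an Ahlfors--David (AD) regular set. Jaye and Nazarov showed that $\bar z/z^2$ also fails $(*)$, and Mateu and Prat \cite{MP} extended this to kernels given by harmonic polynomials of odd degree at least three. The measure in \cite{JN} has zero lower density. It is assembled from discs, and it works because the transform of area measure on a disc vanishes on that disc.

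Our first theorem shows that an approximate form of this phenomenon is the only obstruction to $(*)$. Let $\M$ be the class of non-zero measures with a bounded, compactly supported density with respect to area. For $\mu\in\M$ write
$$\E(\mu)=\int|T\mu|^2\,d\mu .$$

\begin{thm}\label{thm1} For a kernel $K$, the following are equivalent.
\begin{enumerate}
\item[(a)] $K$ has property $(*)$.
\item[(b)] $T\mu$ is unbounded on $\C\setminus\supp\mu$ for every non-zero $1$-dimensional measure $\mu$ whose lower density vanishes $\mu$-almost everywhere.
\item[(c)] For each $\delta>0$ there is $\kappa>0$ such that
$$\E(\mu)\ge\kappa\,\mu(\{M\mu>\delta\})\quad\text{for all }\mu\in\M\text{ with }M\mu\le1.$$
\end{enumerate}
If these conditions hold, then every AD-regular measure $\mu$ for which $T$ is bounded in $L^2(\mu)$ is uniformly rectifiable. If they fail, then there is a counterexample to $(*)$ with compact, purely unrectifiable support.
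\end{thm}

Neither (b) nor (c) refers to flatness. For the Riesz transform in codimension one, measures of zero lower density \cite{ENV} and AD-regular measures \cite{NToV} were handled by separate theorems. Theorem \ref{thm1} shows that, in the plane, a result of the first kind always implies one of the second kind.

Removing the restriction $M\mu\le 1$ from (c) leads to a second characterization. Let $c^2(\mu)$ be the curvature of $\mu$, and let $\gamma$ be analytic capacity. For a compact set $E$, let $\gamma_K(E)$ be the supremum of $\mu(E)$ over the measures on $E$ with $M\mu\le1$ and $|T\mu|\le1$ almost everywhere in the plane.

\begin{thm}\label{thm2} For a kernel $K$, the following are equivalent.
\begin{enumerate}
\item[(a)] Whenever $M\mu$ is bounded and $T$ is bounded in $L^2(\mu)$, the Cauchy transform is bounded in $L^2(\mu)$.
\item[(b)] $\gamma_K(E)=0$ whenever $\gamma(E)=0$.
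\item[(c)] There is $\kappa>0$ such that $\E(\mu)\ge\kappa\,\mu(\{M\mu>1\})$ for all $\mu\in\M$.
\item[(d)] There is $\kappa>0$ such that $\E(\mu)\ge\kappa\, c^2(\mu)$ for all $\mu\in\M$.
\end{enumerate}
Such kernels have property $(*)$ and satisfy $\gamma_K\le C\gamma$. They form an open set for the norm $\|\Omega\|_{C^3}$.
\end{thm}

The converse of the implication in (a) holds for every kernel \cite{Tol04}. The main content of the theorem is the passage from (c) to (d). It settles, in one argument, every kernel to which the curvature method applies directly.

\begin{thm}\label{thm3} Every non-zero kernel with $p\ge0$ satisfies the conditions of Theorem \ref{thm2}. This includes every real kernel for which the set $\{K>1\}$ is convex and non-empty.
\end{thm}

No pointwise comparison of $p$ with the curvature is assumed. For example, the theorem applies to certain kernels supported in an arbitrarily narrow double cone. We do not know whether Theorems \ref{thm1} and \ref{thm2} describe the same class of kernels.

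The proofs rest on a deformation. The set where the curvature potential of a measure is large has small analytic capacity, and this allows us to rescale the measure on that set without rotating it. By rescaling slowly over many generations, we make the density rise and then fall. When the position of the peak is averaged, the first order change in $\E$ cancels. Thus large curvature at a small cost in $\E$ yields a peak of density at a small cost in $\E$, and this is what the conditions (c) forbid.

The averaging is modelled on the IMS localization formula \cite{CFKS}. The stopping rule is in the spirit of \cite{Leg,Tol05}, and the maps of Lemma \ref{collapse} are related to constructions in \cite{ACP,Bat}. The counterexamples follow the scheme of \cite{JN}.

\section{Notation}
\begin{itemize}
\item Discs $B(x,r)$ are open, $aB$ is the concentric dilate of $B$, and $r_B$ is its radius. We write $\|\mu\|=\mu(\C)$.
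\item $C$ denotes a constant that depends at most on $K$, unless other dependence is indicated.
\item $\Theta^*(x)$ and $\Theta_*(x)$ are the upper and lower limits of $\mu(B(x,r))/r$ as $r\to0$.
\item $T_r\mu$ is the integral defining $T\mu$ restricted to $|x-y|\ge r$, and $T_*\mu=\sup_r|T_r\mu|$. Boundedness in $L^2(\mu)$ means uniform boundedness of the truncations.
\item A triple $\Delta=(x,y,z)$ has diameter $\ell=\ell(\Delta)$. It is \emph{ordered} if $0<|x-y|\le|x-z|\le|y-z|$. Its curvature $c(\Delta)$ is the reciprocal of its circumradius, and is $0$ for degenerate triples.
\item $c_\mu(x)^2=\iint c(x,y,z)^2d\mu(y)d\mu(z)$, $\;c^2(\mu)=\int c_\mu^2\,d\mu$, and $U_\mu=M\mu+c_\mu$.
\item The divided differences of a complex function $u$ are
$$u[x,y]=\frac{u(x)-u(y)}{x-y},\qquad u[\Delta]=u[x,y,z]=\frac{u[x,y]-u[x,z]}{y-z}.$$
They are symmetric in their arguments. If $u$ is $1$-Lipschitz, then $|u[\Delta]|\le2/\ell$. If $u(z)=\bar z$, then $|u[\Delta]|=c(\Delta)$.
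\item $\mu_\eps$ is the convolution of $\mu$ with normalized area measure on $B(0,\eps)$.
\end{itemize}

\section{Known results}

We use the following theorems. Most of them can be found in \cite{Tol14}.

\smallskip
(F1) \emph{Analytic capacity} \cite{Tol02,Tol03}. For compact $E$, $\gamma(E)$ is comparable to the supremum of $\|\mu\|$ over measures on $E$ with $M\mu\le1$ and $c^2(\mu)\le\|\mu\|$. The capacity $\gamma$ is semiadditive on Borel sets, and $\gamma(\{U_\nu>\lambda\})\le C\|\nu\|/\lambda$ for every finite measure $\nu$. Recall also that $\gamma\le\Hh$, and that a continuum $\Gamma$ has $\gamma(\Gamma)\ge\frac14\diam\Gamma$. Hence there is an absolute constant $C_0\ge 1$ with
\begin{equation}\label{continuum}
\diam\Gamma\le C_0\bigl(\Hh(\Gamma\cap\{U_\nu\le\lambda\})+\|\nu\|/\lambda\bigr).
\end{equation}

(F2) \emph{Bilipschitz maps} \cite[Theorem 1.3]{Tol05}. If $\nu$ has compact support, $M\nu\le\lambda$, and $\phi:\C\to\C$ is $2$-bilipschitz, then $c^2(\phi_\#\nu)\le C(\lambda^2\|\nu\|+c^2(\nu))$.

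\smallskip
(F3) \emph{Curvature.} A set $E$ of finite length with $c^2(\Hh|_E)<\infty$ is rectifiable \cite{Leg}. If $M\mu$ is bounded, then the Cauchy transform is bounded in $L^2(\mu)$ if and only if $c^2(\mu|_Q)\le C\mu(Q)$ for all squares $Q$ \cite{Tol14}. An AD-regular measure with $c^2(\mu|_B)\le Cr_B$ for all discs $B$ is uniformly rectifiable \cite{MMV}.

\smallskip
(F4) \emph{Big pieces and duality.} Let $\mu\neq0$ have compact support, with $M\mu$ bounded and $T_*\mu\in L^1(\mu)$. Then each set of full measure contains a compact set $F$ with $\mu(F)>0$ such that $T$ is bounded in $L^2(\mu|_F)$. This is a special case of the $Tb$ theorem of \cite{NTV}; see \cite{FV} for general kernels. Moreover, there is then a function $0\le h\le1$ with $\int_Fh\,d\mu>0$ such that $T(h\mu|_F)\in L^\infty(\C)$. This is the usual dualization of the weak $(1,1)$ inequality \cite{Chr,Tol14}.

\smallskip
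We shall also need two simple facts about mollification. First, $\sup M\mu_\eps\le\sup M\mu$. Second, $|T\mu_\eps(x+w)-T_{3\eps}\mu(x)|\le CM\mu(x)$ when $|w|\le\eps$. Therefore, for compactly supported $\mu$ with $M\mu$ bounded,
\begin{equation}\label{moll}
\E(\mu_\eps)\le C'\|\mu\|\quad\text{if $T\mu\in L^\infty(\C)$ or $T$ is bounded in $L^2(\mu)$.}
\end{equation}
Here $C'$ depends only on $K$ and the assumed bounds.

\section{Triangles}

For $\mu\in\M$, Fubini's theorem gives $\E(\mu)=\frac13\iiint p\,d\mu^3$. Our first observation is that $p$ is always a smooth multiple of $c^2$.

\begin{lem}\label{factor} If $\vartheta_1,\vartheta_2,\vartheta_3$ are the directions of the sides of $\Delta$, then $p(\Delta)=c(\Delta)^2q(\vartheta_1,\vartheta_2,\vartheta_3)$, where
\begin{equation}\label{qdef}
q=\frac{\sum_{\rm cyc}\langle\Omega(\vartheta_1),\Omega(\vartheta_2)\rangle\sin(\vartheta_2-\vartheta_1)}{4\prod_{\rm cyc}\sin(\vartheta_1-\vartheta_2)}.
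\end{equation}
The function $q$ is smooth, symmetric, and $\pi$-periodic in each variable. Also $|q|\le C\|\Omega\|_{C^3}^2$ with an absolute constant.
\end{lem}

\begin{proof} Let $e_1,e_2,e_3$ be the sides, oriented so that their sum is zero. Then $p=-\sum_{j<k}\langle K(e_j),K(e_k)\rangle$. By the law of sines, $e_1=t\sin(\vartheta_2-\vartheta_3)e^{i\vartheta_1}$, and cyclically, where $t$ is real and $|t|=2/c(\Delta)$. This gives (\ref{qdef}). The numerator is smooth, alternating, and $\pi$-periodic in each variable. It can therefore be divided by the three sines in turn, and each division costs one derivative. Collinear triples follow by continuity.
\end{proof}

For an ordered triple $\Delta=(x,y,z)$, define the seminorm
$$N_\Delta(u)=|u[\Delta]|+c(\Delta)\,|u[x,z]|.$$

\begin{lem}\label{taylor} For each ordered triple there is a real-linear functional $L_\Delta$ such that $|L_\Delta(u)|\le Cc(\Delta)N_\Delta(u)$ and
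$$|p(\phi\Delta)-p(\Delta)-L_\Delta(u)|\le CN_\Delta(u)^2$$
whenever $\phi=\id+u$ is injective on $\Delta$ and $|u[x,z]|,|u[y,z]|\le\frac14$.
\end{lem}

\begin{proof} Let $\vartheta_1,\vartheta_2,\vartheta_3$ be the arguments of $x-y$, $x-z$, $y-z$, and let $a_1,a_2,a_3$ be the divided differences of $u$ on these sides. Write $N=N_\Delta(u)$, $W=\max|a_k|$, and $s=|\sin(\vartheta_1-\vartheta_2)|=c(\Delta)\ell/2$. Then $|a_k-a_2|\le\ell N$, and so $sW\le C\ell N$.

Suppose first that $W\le\frac12$. For $0\le t\le1$, the value of $p$ at $(\id+tu)\Delta$ is $f(t)=\ell^{-2}S(t)^2Q(t)$, where
$$S=\sin\Bigl(\vartheta_1-\vartheta_2+\arg\frac{1+ta_1}{1+ta_2}\Bigr),\qquad
Q=\frac{4q\bigl((\vartheta_k+\arg(1+ta_k))_k\bigr)}{|1+ta_3|^2}.$$
We have $|S|\le s+C\ell N$, $|S'|\le C\ell N$, $|S''|\le C\ell NW$, and $|Q^{(k)}|\le CW^k$ for $k\le2$. Hence $|f'(0)|\le Cc(\Delta)N$ and $|f''|\le CN^2$. Set $L_\Delta(u)=f'(0)$. This is linear in $u$, so its bound extends to all $u$.

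If $W>\frac12$, then $|a_1-a_2|\ge\frac14$, and so $N\ge1/(4\ell)$. As $\phi\Delta$ has diameter at least $\frac34\ell$, each of the three terms is then at most $CN^2$.
\end{proof}

To integrate $N_\Delta(u)^2$, we use the following consequence of (F2).

\begin{lem}\label{bend} If $\nu$ has compact support, $M\nu\le\lambda$, and $u$ is $1$-Lipschitz on $\C$, then
$$\iiint|u[\Delta]|^2d\nu^3\le C(\lambda^2\|\nu\|+c^2(\nu)).$$
\end{lem}

\begin{proof} Keep the notation of the last proof. For $b\in\{\frac1{10},\frac i{10}\}$, let $\phi_b=\id+bu$ and $\alpha_b=\arg\frac{1+ba_1}{1+ba_2}$. Then
$$|\sin\alpha_b|\le|\sin(\vartheta_1-\vartheta_2+\alpha_b)|+s\le\ell\bigl(c(\phi_b\Delta)+c(\Delta)\bigr).$$
On the other hand, $|\sin\alpha_b|$ is comparable to $\bigl|\Im\frac{b(a_1-a_2)}{1+ba_2}\bigr|$. For one of the two values of $b$, this is at least $|a_1-a_2|/20=\ell|u[\Delta]|/20$. Now apply (F2) to both maps.
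\end{proof}

We need a version in which the measure is controlled only down to a variable scale.

\begin{lem}\label{local} Let $\nu\in\M$, let $d\ge0$ be $1$-Lipschitz, and let $\lambda>0$. Suppose that for each $x\in\supp\nu$ there is $x'$ with $|x-x'|\le d(x)$ and $U_\nu(x')\le\lambda$. Then
\begin{equation}\label{pointwise}
\iint_{|x-y|,|x-z|\ge d(x)/100}c(x,y,z)^2d\nu(y)d\nu(z)\le C\lambda^2\quad\text{for }x\in\supp\nu.
\end{equation}
Moreover, if $u$ is $1$-Lipschitz, then the integral of $|u[\Delta]|^2d\nu^3$ over the triples with $\max_{v\in\Delta}d(v)\le101\ell$ is at most $C\lambda^2\|\nu\|$.
\end{lem}

\begin{proof} For $v\in\supp\nu$ we have $\nu(B(v,r))\le\lambda(r+d(v))$. So, if $d(v)>0$,
\begin{equation}\label{tail}
\int\frac{d(v)}{(d(v)+|v-w|)^2}\,d\nu(w)\le C\lambda .
\end{equation}
Consider a triple $(v,v',v'')$ with $|v-v'|\le100d(v)$ and $d(v)\le101\ell$. Then $|u[\Delta]|\le C/(d(v)+|v-v''|)$. By (\ref{tail}), such triples contribute at most $C\lambda^2$ for each fixed $v$.

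Next, if $0<|x-\tilde x|\le\frac1{10}\min(|x-y|,|x-z|)$, then
\begin{equation}\label{move}
\begin{split}|u[x,y,z]-u[\tilde x,y,z]|&=\frac{|x-\tilde x|}{|x-z|}\,\bigl|u[x,\tilde x,y]-u[\tilde x,y,z]\bigr|\\&\le\frac{C|x-\tilde x|}{|x-y||x-z|}.\end{split}
\end{equation}
Take $u(z)=\bar z$ and $\tilde x=x'$, and use (\ref{tail}) on the region $|x-y|,|x-z|>100d(x)$. Together with the first paragraph, this proves (\ref{pointwise}).

For the second assertion, it remains to treat the \emph{spread} triples, in which $|v-v'|>100d(v)$ for every pair of vertices. Move each point $x$ to a random point $\tilde x=x+\frac12\xi d(x)$, with $\xi$ uniform in the unit disc. Let $\tilde\nu$ be the resulting measure. The points that can land in $B(w,r)$ lie in $B(w,2r+d(w))$, and have total mass at most $C\lambda(r+d(w))$. If $r\le d(w)/4$, each lands there with probability at most $Cr^2/d(w)^2$. Hence
\begin{equation}\label{smear}
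\tilde\nu(B(w,r))\le C\lambda r\min(1,r/d(w)).
\end{equation}

Move the vertices of a spread triple independently. By (\ref{move}), $u[\Delta]$ changes by at most
$$C\sum_{v\in\Delta}\frac{d(v)}{|v-v'||v-v''|}.$$
By (\ref{tail}), the square of this expression has integral at most $C\lambda^2\|\nu\|$ over the spread triples. In view of Lemma \ref{bend}, it is therefore enough to show that $c^2(\tilde\nu)\le C\lambda^2\|\nu\|$.

The images of spread triples satisfy this bound by (\ref{pointwise}) and the estimate just made. The image of any other triple has vertices $v,v'$ with $|v-v'|\le Cd(v)$. For fixed $v$, these triples contribute at most
$$\int_{B(v,Cd(v))}\int\frac{C\,d\tilde\nu(v'')\,d\tilde\nu(v')}{(|v-v'|+|v-v''|)^2}\le C\lambda\int_{B(v,Cd(v))}\frac{d\tilde\nu(v')}{|v-v'|}\le C\lambda^2,$$
by (\ref{smear}).
\end{proof}

\section{The generations of a measure}\label{gens}

Fix $\mu\in\M$, and set $\eta=2^{-30}$ and $\Lambda=4C_0/\eta$. Fix a Lipschitz function $\varphi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,\frac12]$ and vanishes on $[\frac23,\infty)$.

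We define open sets $G_0\supset G_1\supset\cdots$, scales $d_j$, and densities $\theta_j>0$. Let $G_0=\C$, let $d_0$ be the constant $100\diam\supp\mu$, and let $\theta_0=\|\mu\|/d_0$. For $x\in G_j$, put
$$m_j(x)=\frac1{d_j(x)}\int\varphi\Bigl(\frac{|x-y|}{d_j(x)}\Bigr)d\mu(y),\qquad
\theta_j^-(x)=\min_{|y-x|\le d_j(x)/100}\theta_j(y).$$
Then set
\begin{gather*}
G_{j+1}=\bigl\{x\in G_j:\ U_{\mu|_{B(x,d_j(x)/4)}}(x)>\Lambda\theta_j^-(x)\bigr\},\\
d_{j+1}=\dist(\,\cdot\,,\C\setminus G_{j+1}),\qquad\theta_{j+1}=\tfrac12\theta_j+m_{j+1}\ \text{ on }G_{j+1}.
\end{gather*}
The set $G_{j+1}$ is open by Fatou's lemma. Note that $\theta_j\ge m_j$, and that $\theta_0=m_0$ on $\supp\mu$.

The set $G_{j+1}$ is sparse in $G_j$. To see this, let $x_0\in G_j$, $d=d_j(x_0)$, and $\nu=\mu|_{B(x_0,d/3)}$. If $|x-x_0|\le d/20$, then $B(x,d_j(x)/4)\subset B(x_0,d/3)$ and $\theta_j^-(x)\ge\|\nu\|/(2d)$. So any such $x$ in $G_{j+1}$ satisfies $U_\nu(x)>\Lambda\|\nu\|/(2d)$. By (\ref{continuum}),
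\begin{equation}\label{sparse}
\diam\Gamma\le C_0\Hh(\Gamma\setminus G_{j+1})+\tfrac\eta2d
\end{equation}
for every continuum $\Gamma\subset\overline{B(x_0,d/20)}$. (If $\nu=0$, then $G_{j+1}$ misses this disc.)

We shall use the following properties of the construction.

(i) $d_{j+1}\le\eta d_j$.

(ii) If $x\in G_j$ and $r\le d_j(x)$, then $\mu(B(x,r))\le C\theta_j(x)(r+d_{j+1}(x))$. For $j=0$ this holds for all $r$.

(iii) $\frac12\theta_j\le\theta_{j+1}\le C\theta_j$ on $G_{j+1}$, and $|\nabla\log\theta_j|\le C/d_j$ on $G_j$.

(iv) $G_j$ is empty for large $j$.

Property (i) follows from (\ref{sparse}), applied to a segment in $G_{j+1}$. For $x\in G_j$, let $x'$ be a nearest point outside $G_{j+1}$. By (i), $x'\in G_j$ and $\theta_j^-(x')\le\theta_j(x)$. Thus
\begin{equation}\label{nearest}
U_{\mu|_{B(x',d_j(x')/4)}}(x')\le\Lambda\theta_j(x).
\end{equation}
This gives (ii) for $r\le d_j(x)/8$. For larger $r$, use the preceding generation, or the definition of $\theta_0$.

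By (ii), $m_{j+1}\le C\theta_j$ and $|\nabla m_{j+1}|\le C\theta_j/d_{j+1}$. If $|\nabla\log\theta_j|\le C_1/d_j$, it follows that $|\nabla\log\theta_{j+1}|\le(\eta C_1+2C)/d_{j+1}$. This proves (iii). Finally, the density of $\mu$ is bounded, so $U_{\mu|_{B(x,r)}}(x)\le C(\mu)r$. As $d_j\le\eta^jd_0$ and $\theta_j\ge2^{-j}\theta_0$, we obtain (iv).

The next lemma collapses the components of $G_{j+1}$ while hardly moving any point.

\begin{lem}\label{collapse} There is a map $\psi_j:\C\to\C$ that is locally constant on $G_{j+1}$, and such that $g_j=\id-\psi_j$ is $C$-Lipschitz and satisfies $|g_j|\le\eta d_j$.
\end{lem}

\begin{proof} For a polygonal path $\Gamma\subset G_j$ from $x$ to $y$, let $\mathcal L(\Gamma)$ be the length it travels outside $G_{j+1}$. We claim that
\begin{equation}\label{path}
|x-y|\le3C_0\mathcal L(\Gamma)+\tfrac\eta2d_j(x).
\end{equation}
Put $z_0=x$, and let $z_{k+1}$ be the first point after $z_k$ at distance $d_j(z_k)/20$ from it. The process ends at some $z_n$. By (\ref{sparse}), $|z_{k+1}-z_k|$ is at most $2C_0$ times the value of $\mathcal L$ on the corresponding arc. On the last arc, apply (\ref{sparse}) with $d_j(z_n)\le d_j(x)+2C_0\mathcal L(\Gamma)$. Adding these estimates gives (\ref{path}).

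For $x\in G_j$, define
$$\Re\psi_j(x)=\inf\bigl(\Re y+3C_0\mathcal L(\Gamma)\bigr),$$
where the infimum is over all such paths starting at $x$. Define $\Im\psi_j$ in the same way, and put $\psi_j=\id$ off $G_j$. The trivial path and (\ref{path}) give $|g_j|\le\eta d_j$. By attaching a segment to the start of a path, we see that $\psi_j$ is $C$-Lipschitz on each segment in $G_j$, and constant on each segment in $G_{j+1}$. If the segment $[x,y]$ leaves $G_j$, then $|g_j(x)|+|g_j(y)|\le2\eta|x-y|$.
\end{proof}

Let $\mathcal W_j$ be a maximal family of discs $B=B(x_B,d_j(x_B)/100)$, $x_B\in G_j$, for which the discs $\frac15B$ are disjoint. Then $\mathcal W_j$ covers $G_j$ and the discs $50B$ have bounded overlap. On $50B$, both $d_j$ and $\theta_j$ are comparable to their values at $x_B$.

The \emph{generation} of an ordered triple $\Delta=(x,y,z)$ in $\supp\mu$ is the largest $j$ with $\ell\le d_j(x)/100$. If $x\in B\in\mathcal W_j$, we say that $\Delta$ \emph{belongs to} $B$. In this case $\Delta\subset3B$, and $d_{j+1}(v)\le101\ell$ at each vertex $v$.

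By (\ref{nearest}), Lemma \ref{local} applies to $\nu=\mu|_{3B}$ with $d=d_{j+1}$ and $\lambda=C\theta_j(x_B)$. Since Lipschitz functions extend from $3B$ to the plane,
\begin{equation}\label{corona}
\iiint_{\Delta\text{ belongs to }B}|u[\Delta]|^2d\mu^3\le C\int_{3B}\theta_j^2\,d\mu
\end{equation}
whenever $u$ is $1$-Lipschitz on $3B$. In particular,
\begin{equation}\label{Sdef}
c^2(\mu)\le CS,\qquad\text{where }S=\sum_j\int_{G_j}\theta_j^2\,d\mu<\infty.
\end{equation}

\section{A slowly varying dilation}

A \emph{clock} consists of a constant $\tau_0\in\R^2$ and locally Lipschitz maps $\tau_{j+1}:G_j\to\R^2$, $j\ge0$, such that $\tau_{j+1}$ is locally constant on $G_{j+1}$ and
$$|\tau_{j+1}-\tau_j|\le A,\qquad|\nabla\tau_{j+1}|\le A/d_j\qquad\text{on }G_j.$$
Here $A\ge1$ is an absolute constant, large enough for the two clocks used below. The clock \emph{runs} on the set $H_j=\{x\in G_j:\tau_{j+1}(x)\ne\tau_j(x)\}$. For $R\in C^1(\R^2)$, put
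$$w_j^R=\bigl(R(\tau_{j+1})-R(\tau_j)\bigr)g_j,\qquad\Phi^R=R(\tau_0)\id+\sum_jw_j^R,$$
with $w_j^R=0$ off $G_j$. At the scales of generation $j$, the map $\Phi^R$ will be close to a dilation by $R(\tau_j)$.

For $s\in\R^2$ write $\langle s\rangle=\sqrt{1+|s|^2}$. Given small $\alpha,\alpha'>0$, set
$$\chi(s)=\langle s\rangle^{-\alpha}e^{-\alpha'(\langle s\rangle-1)},\qquad\sigma(s)=\frac{\alpha}{\langle s\rangle}+\alpha',\qquad\mathcal D=\int_{\R^2}\chi^2\sigma^2 .$$
Then $0<\chi\le1$, $\chi\in L^2$, and
\begin{equation}\label{chi}
|\nabla\log\chi|\le\sigma\le\alpha+\alpha',\qquad\sigma(s+h)\le(1+|h|)\sigma(s).
\end{equation}
For fixed $\alpha$, we have $\mathcal D\le2\pi\alpha+o(1)$ as $\alpha'\to0$. So $\mathcal D$ can be made as small as we wish. No constant $C$ below depends on $\alpha$ or $\alpha'$.

For $t\in\R^2$, define
$$R_t=1/\chi(\,\cdot-t),\qquad\phi_t=\Phi^{R_t},\qquad\nu_t=(\phi_t)_\#\mu .$$

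\begin{prop}\label{deform} Provided that $\alpha+\alpha'$ is smaller than an absolute constant, the following statements hold.
\begin{enumerate}
\item $\phi_t$ is bilipschitz and $|\phi_t(x)-\phi_t(y)|\ge\frac12|x-y|$. In particular $\nu_t\in\M$ and $\sup M\nu_t\le C\sup M\mu$.
\item If $x\in G_j$ and $|\tau_j(x)-t|\le A$, then $M\nu_t(\phi_t(x))\ge m_j(x)/C$.
\item We have
$$\int_{\R^2}\E(\nu_t)\,dt\le\|\chi\|_2^2\,\E(\mu)+C\mathcal D\sum_j\sum_{\substack{B\in\mathcal W_j\\3B\cap H_j\ne\varnothing}}\int_{3B}\theta_j^2\,d\mu.$$
\end{enumerate}
\end{prop}

\begin{proof} Let $V$ be a disc in $G_j$, or the whole plane if $j=0$. On $V$, the clock $\tau_j$ has a constant value $a$. For $i<j$, the functions $\tau_i$, $\tau_{i+1}$ and $\psi_i$ are constant on $V$. Hence
\begin{equation}\label{telescope}
\Phi^R=R(a)\id+\text{const}+\sum_{i\ge j}w_i^R\quad\text{on }V.
\end{equation}

Call $R$ \emph{$E$-slow} if $|\nabla R(b)|\le E\,2^{|b-a|/A}$ for all $b$. On $V\cap G_i$ we have $|\tau_i-a|\le A(i-j)$. So, if $R$ is $E$-slow, then on $V$ the function $w_i^R$ is bounded by $CE2^{i-j}d_i$, has Lipschitz constant at most $CE2^{i-j}$, and vanishes off $H_i$. For $v,v'\in V$ this gives
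\begin{equation}\label{pair}
|w_i^R[v,v']|\le CE2^{i-j}\bigl(n_i(v,v')+n_i(v',v)\bigr),
\end{equation}
where $n_i(v,v')=\mathbf 1_{H_i}(v)\min(1,d_i(v)/|v-v'|)$. By property (i),
\begin{equation}\label{pairsum}
\sum_{i\ge j}|w_i^R[v,v']|\le CE\quad\text{if }d_{j+1}(v),d_{j+1}(v')\le202|v-v'|.
\end{equation}
By (\ref{chi}), the function $R_t/R_t(a)$ is $C\sigma(a-t)$-slow.

Given $x\ne y$, take the largest $j$ with $|x-y|\le d_j(x)/100$, or $j=0$ if there is none. Then (\ref{telescope}) and (\ref{pairsum}) show that
$$\phi_t[x,y]=R_t(\tau_j(x))\bigl(1+O(\alpha+\alpha')\bigr).$$
Since $R_t\ge1$ and there are finitely many generations, (1) follows.

In the situation of (2), take $V=B(x,d_j(x))$. Then $R_t(a)\le C$, and (\ref{telescope}) shows that $\phi_t(V)\subset B(\phi_t(x),Cd_j(x))$. As $\mu(V)\ge m_j(x)d_j(x)$, this proves (2).

For (3), fix an ordered triple $\Delta$ belonging to $B\in\mathcal W_j$, and take $V=3B$. On $V$,
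$$\phi_t=R_t(a)(\id+u_t)+\text{const},\qquad u_t=\sum_{i\ge j}w_i^{R_t/R_t(a)}.$$
The two longer sides of $\Delta$ have length at least $\ell/2$. By (\ref{pairsum}), Lemma \ref{taylor} applies to $u_t$. Since $p$ is homogeneous of degree $-2$, we obtain
\begin{equation}\label{average}
\begin{split}\int p(\phi_t\Delta)\,dt\le{}&\|\chi\|_2^2\,p(\Delta)+L_\Delta\Bigl(\sum_{i\ge j}w_i^{\bar R}\Bigr)\\&+C\int\chi(a-t)^2N_\Delta(u_t)^2dt,\end{split}
\end{equation}
where $\bar R(a+h)=\int\chi(s)^3\chi(s+h)^{-1}ds$.

The key point is that $\bar R$ is $C\mathcal D$-slow. Indeed, integrate by parts, and note that $\int\chi^{-1}\nabla(\chi^3)=\frac32\int\nabla(\chi^2)=0$. This gives
$$\nabla\bar R(a+h)=-\int\nabla(\chi^3)(s)\Bigl(\frac1{\chi(s+h)}-\frac1{\chi(s)}\Bigr)ds .$$
By (\ref{chi}), the right side is at most $3\mathcal D|h|(1+|h|)e^{(\alpha+\alpha')|h|}$ in modulus.

We now estimate the last two terms of (\ref{average}). In each of them we separate the index $i=j$ from the indices $i>j$.

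\emph{The index $i=j$.} If $R$ is $E$-slow, then $w_j^R$ is $CE$-Lipschitz on $3B$, and it vanishes there unless $3B$ meets $H_j$. By (\ref{corona}), applied to $w_j^R$ and to $\bar z$,
$$\iiint_{\Delta\text{ belongs to }B}N_\Delta(w_j^R)^2d\mu^3\le CE^2\int_{3B}\theta_j^2\,d\mu.$$
Use this with $E=C\sigma(a-t)$ for the quadratic term. For the linear term, use it with $E=C\mathcal D$, together with $|L_\Delta|\le Cc(\Delta)N_\Delta$ and the Cauchy--Schwarz inequality. Both contributions are at most $C\mathcal D\int_{3B}\theta_j^2\,d\mu$, and they vanish unless $3B$ meets $H_j$.

\emph{The indices $i>j$.} Let $n_i(\Delta)\le6$ be the sum of $n_i(v,v')$ over ordered pairs of vertices. By (\ref{pair}), $N_\Delta(w_i^R)\le CE2^{i-j}n_i(\Delta)/\ell$. Also $c(\Delta)\le2/\ell$. So these indices contribute to (\ref{average}) at most
\begin{equation}\label{deep}
C\mathcal D\,\ell^{-2}\sum_{i>j}8^{i-j}n_i(\Delta).
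\end{equation}

Fix $i\ge1$ and a vertex $v\in H_i$. Write $d=d_i(v)$ and $\theta=\theta_i(v)$. If a triple containing $v$ has generation $j<i$, then $d\le101\eta^{i-j-1}\ell$. Hence $\ell\ge d/101$ and $8^{i-j}\le C(\ell/d)^{1/10}$.

Next, suppose that $d_{k+1}(v)\le r\le d_k(v)$ with $k<i$, or that $k=0$ and $r\ge d_0$. Properties (ii) and (iii) give $\mu(B(v,r))\le C2^{i-k}\theta r$. By (i), it follows that
$$\mu(B(v,r))\le C\theta r(r/d)^{1/10}\quad\text{for all }r\ge d.$$
Thus, over the triples $(v,v',v'')$ with $2^nd\le \ell<2^{n+1}d$, the integral of $\ell^{-2}8^{i-j}n_i(v,v')$ in $v'$ and $v''$ is at most
$$C(2^nd)^{-2}\,2^{n/10}\cdot\theta d\,2^{n/10}\cdot\theta2^nd\,2^{n/10}=C\theta^22^{-7n/10}.$$
Summing over $n\ge-7$, we find that the integral of (\ref{deep}) is at most $C\mathcal D\sum_i\int_{H_i}\theta_i^2\,d\mu$. This is again bounded by the last term in (3).

Finally, $|p(\phi_t\Delta)|\le C\chi(a-t)^2\ell^{-2}$, and $\ell^{-2}$ is $\mu^3$-integrable. We may therefore integrate (\ref{average}) over the ordered triples and use Fubini's theorem. This proves (3).
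\end{proof}

\section{From density to curvature}

\begin{prop}\label{curv} In Theorem \ref{thm2}, condition (c) implies condition (d).
\end{prop}

\begin{proof} By homogeneity, (c) gives $\lambda^2\nu(\{M\nu>\lambda\})\le C\E(\nu)$ for all $\nu\in\M$ and $\lambda>0$. Given $\mu\in\M$, we use a clock that records both the generation and the density:
$$\tau_0=(0,\log\theta_0),\qquad\tau_{j+1}=(j+1,\log\theta_j\circ\psi_j).$$
This is a clock by property (iii) and Lemma \ref{collapse}. Moreover, $|\tau_j-(j,\log\theta_j)|\le C$ on $G_j$.

Let $F_j=\{x\in G_j:m_j(x)\ge\theta_j(x)/4\}$. Take $t=(t_1,t_2)$ with $|t_1-j|<\frac12$. If $x\in F_j$ and $|\log\theta_j(x)-t_2|<\frac12$, then Proposition \ref{deform}(2) gives $M\nu_t(\phi_t(x))>e^{t_2}/C$. Hence
$$\int_{F_j\cap\{|\log\theta_j-t_2|<1/2\}}\theta_j^2\,d\mu\le C\E(\nu_t).$$
Integrate over the strip $|t_1-j|<\frac12$ and sum over $j$. With $S$ as in (\ref{Sdef}), Proposition \ref{deform}(3) yields
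$$\sum_j\int_{F_j}\theta_j^2\,d\mu\le C\|\chi\|_2^2\,\E(\mu)+C\mathcal DS.$$
The set $F_0$ contains $\supp\mu$. On $G_j\setminus F_j$, with $j\ge1$, we have $\theta_j<\frac23\theta_{j-1}$. So the left side is at least $\frac59S$. Choose $\chi$ with $C\mathcal D\le\frac19$. Then $S\le C\E(\mu)$, and (\ref{Sdef}) gives (d).
\end{proof}

\section{From density to rectifiability}

In this section we assume condition (c) of Theorem \ref{thm1}. That condition concerns only densities comparable to the maximal one, so the clock will run only in dense discs.

\begin{prop}\label{count} If $\mu\in\M$ and $M\mu\le1$, then for each $\delta>0$,
$$\sum_j\mu(\{x\in G_j:\theta_j(x)>\delta\})\le C(\delta)\,\E(\mu).$$
\end{prop}

\begin{proof} Note that $m_j\le1$ and $\theta_j\le2$. Let $\delta'>0$, and call $B\in\mathcal W_j$ \emph{heavy} if $\mu(B)\ge\delta'r_B$. Let $\Sigma$ be the sum of the radii of the heavy discs of all generations. Let $n(x)$ be the number of $j$ for which $x$ lies in a heavy disc of $\mathcal W_j$. Then $\Sigma\le(C/\delta')\int n\,d\mu<\infty$.

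Choose $h_j:G_j\to[0,1]$ with $|\nabla h_j|\le C/d_j$, equal to $1$ on $2B$ for each heavy $B\in\mathcal W_j$, and vanishing outside the union of the corresponding discs $3B$. Define a clock by
$$\tau_0=0,\qquad\tau_{j+1}=\tau_j+(h_j\circ\psi_j,0).$$
The set $H_j$ is covered by the discs $4B$ with $B$ heavy. So the double sum in Proposition \ref{deform}(3) is at most $C\Sigma$.

If $x$ lies in a heavy disc of $\mathcal W_j$, then $m_j(x)\ge\delta'/101$ and $\tau_{j+1}(x)=\tau_j(x)+(1,0)$. Thus the $n(x)$ corresponding points $\tau_j(x)$ are at mutual distance at least $1$. By Proposition \ref{deform}(2), $M\nu_t(\phi_t(x))>\delta'/C$ for a set of $t$ of area at least $\frac\pi4n(x)$. As $M\nu_t\le C$, condition (c) applies to $\nu_t/C$. Therefore
$$\Sigma\le\frac C{\delta'}\int\nu_t(\{M\nu_t>\delta'/C\})\,dt\le C(\delta')\bigl(\|\chi\|_2^2\,\E(\mu)+\mathcal D\Sigma\bigr).$$
Taking $\mathcal D$ small in terms of $\delta'$, we obtain $\Sigma\le C(\delta')\E(\mu)$.

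Now let $\delta'=\delta/C$ with $C$ large. If $m_j(x)>\delta/4$, then one of the boundedly many discs of $\mathcal W_j$ that meet $B(x,\frac23d_j(x))$ is heavy. Since $M\mu\le1$, it follows that $\sum_j\mu(\{m_j>\delta/4\})\le C\Sigma$.

Finally, $\theta_j=\sum_{i\le j}2^{i-j}m_i$ on $\supp\mu$. Choose $N$ with $2^{1-N}\le\delta/2$. Then $\theta_j(x)>\delta$ forces $m_i(x)>\delta/4$ for some $i\in(j-N,j]$. The proposition follows.
\end{proof}

\begin{proof}[Proof that (c) implies (a) in Theorem \ref{thm1}] Let $\mu$ be $1$-dimensional, with $T\mu$ bounded off its support. The support has zero area, so $T\mu\in L^\infty(\C)$. If $\zeta$ is a Lipschitz cutoff, then $T(\zeta\mu)-\zeta T\mu$ is bounded. We may thus assume that $\mu$ has compact support, and that $M\mu\le1$. By (\ref{moll}), $\sup_\eps\E(\mu_\eps)<\infty$.

We have $\mu=h\Hh|_{\supp\mu}$ for some $h$, and $\Theta^*>0$ $\mu$-almost everywhere. It suffices to prove that $c_\mu<\infty$ almost everywhere, for then (F3) applies to the sets $\{c_\mu\le n,\ h\ge1/n\}$. Suppose instead that $F=\{\Theta^*>\delta,\ c_\mu=\infty\}$ has positive measure for some $\delta>0$.

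Fix $x\in F$, an integer $N$, and a large absolute constant $C_*$. The points $y$ outside any disc about $x$ make a finite contribution to $c_\mu(x)$. We can therefore find radii $\diam\supp\mu>r_1>\dots>r_N$ with
$$\mu(B(x,r_k))>\delta r_k,\qquad\iint_{r_{k+1}<|y-x|,|z-x|<r_k}c(x,y,z)^2d\mu(y)d\mu(z)>C_*.$$
For small $\eps$, these strict inequalities remain true with $\mu_\eps$ in place of $\mu$, and with any $\tilde x\in B(x,\eps)$ in place of $x$.

Now form the generations of $\mu_\eps$, and let $j_k$ be the largest $j$ with $r_k\le d_j(\tilde x)/100$. By property (ii), $\theta_{j_k}(\tilde x)>\delta/C$. If $j_k=j_{k+1}$, then (\ref{pointwise}) bounds the double integral above by $C\theta_{j_k}(\tilde x)^2\le4C$. This is impossible when $C_*$ is large. Hence $\theta_j(\tilde x)>\delta/C$ for at least $N$ values of $j$.

Integrate over $\tilde x$ and $x$, and let $\eps\to0$. Fatou's lemma and Proposition \ref{count} give
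$$N\mu(F)\le C(\delta)\sup_\eps\E(\mu_\eps).$$
As $N$ is arbitrary, this is a contradiction.
\end{proof}

Proposition \ref{count} also gives a curvature estimate. Call a triple \emph{$\delta$-dense} if $\mu(B(v,\ell))\ge\delta\ell$ for one of its vertices $v$. If such a triple belongs to $B\in\mathcal W_j$, then $\theta_j>\delta/C$ on $3B$, by (ii) and (iii). So (\ref{corona}) yields
\begin{equation}\label{dense}
\iiint_{\Delta\ \delta\text{-dense}}c(\Delta)^2d\mu^3\le C(\delta)\E(\mu)\quad\text{if }\mu\in\M,\ M\mu\le1.
\end{equation}

Suppose now that $\mu$ is AD-regular, $M\mu\le1$, and $T$ is bounded in $L^2(\mu)$. Let $B$ be centred on $\supp\mu$, with $r_B\le\diam\supp\mu$. For the measure $(\mu|_{4B})_\eps$, every triple in $B$ with $\ell\ge4\eps$ and with vertices in the support is $\delta$-dense. Here $\delta$ depends only on the regularity constant. By (\ref{moll}), (\ref{dense}) and Fatou's lemma, $c^2(\mu|_B)\le C(\mu)r_B$. Hence $\mu$ is uniformly rectifiable, by (F3).

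\section{Kernels with non-negative permutations}

\begin{prop}\label{positive} If $K\not\equiv0$ and $p\ge0$, then $\lambda^2\mu(\{M\mu>\lambda\})\le C\E(\mu)$ for all $\mu\in\M$ and $\lambda>0$.
\end{prop}

\begin{proof} Let $P(x)=\iint p(x,y,z)\,d\mu(y)d\mu(z)$, $F=\{P\le\lambda^2\}$, and $\nu=\mu|_F$. Then $\mu(\C\setminus F)\le3\E(\mu)/\lambda^2$. Since $p\ge0$, we also have $\E(\nu|_Q)\le\lambda^2\nu(Q)$ for every Borel set $Q$. We claim that
\begin{equation}\label{growth}
M\nu\le C_1\lambda .
\end{equation}
Granting this, each point with $M\mu>2C_1\lambda$ is the centre of a disc $B$ with $\mu(B)\le2\mu(B\setminus F)$. The Besicovitch covering theorem then finishes the proof.

Choose a unit vector $e$ with $K(e)\ne0$, and let $\Pi$ be the orthogonal projection onto $e^\perp$. For small $b>0$, we have $\pm\langle K(z),K(e)\rangle\ge1/(C|z|)$ on the two halves of the cone $X=\{z:|\Pi z|<b|z|\}$.

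Let $x\in F$, and let $Q$ be the part of one half of $x+X$ on which $r/2\le|y-x|<r$. Then
$$\lambda^2\ge\iint_{Q\times Q}p(x,y,z)\,d\nu^2=|T(\nu|_Q)(x)|^2+2\int_Q\langle K(y-x),T(\nu|_Q)(y)\rangle\,d\nu(y).$$
The first term on the right is at least $(\nu(Q)/r)^2/C$. The second is at most $C\lambda\nu(Q)/r$ in modulus. Hence $\nu(Q)\le C\lambda r$. Summing over dyadic radii gives
\begin{equation}\label{cone}
\nu((x+X)\cap B(x,r))\le C\lambda r\quad\text{for }x\in F,\ r>0.
\end{equation}

We finish with the classical cone argument; compare \cite[Lemma 15.14]{Mat}. Fix a disc of radius $r$, and let $F_0$ be its intersection with $F$. For $x\in F_0$, put
$$h(x)=\sup\{|y-x|:\ y\in F_0,\ |\Pi(y-x)|<b|y-x|/20\},$$
with $\sup\varnothing=0$. The set $\{h=0\}$ lies on a Lipschitz graph, so it is $\nu$-null.

If $h=h(x)>0$, choose $y$ as in the supremum with $|y-x|>h/2$. Let $I_x$ be the open interval in $e^\perp$ with centre $\Pi x$ and radius $bh/20$. Any $w\in F_0$ with $\Pi w\in I_x$ has $|w-x|\le h$, by the definition of $h$. One of the points $v\in\{x,y\}$ satisfies $|w-v|>h/4$, and then $w\in(v+X)\cap B(v,3h)$. By (\ref{cone}),
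$$\nu(F_0\cap\Pi^{-1}I_x)\le C\lambda|I_x|.$$
All the $I_x$ lie in an interval of length $3r$. Each compact subset of their union has a subcover of multiplicity at most two. Thus $\nu(F_0)\le C\lambda r$, which is (\ref{growth}).
\end{proof}

\section{The construction of the counterexamples}

We begin with a standard form of Cotlar's inequality, in which antisymmetry replaces the boundedness of the operator.

\begin{lem}\label{cotlar} If $\mu\in\M$ and $M\mu\le2$, then $\int(T_*\mu)^2d\mu\le C(\E(\mu)+\|\mu\|)$.
\end{lem}

\begin{proof} Let $x$ be a Lebesgue point at which the density of $\mu$ is positive, and let $r>0$. There is a largest $\rho=4^{-k}r$, $k\ge0$, with $\mu(B(x,\rho))\le100\mu(B(x,\rho/4))$. The ratios $\mu(B(x,4^{-i}r))/(4^{-i}r)$ decrease geometrically for $i\le k$. So $|T_r\mu(x)-T_\rho\mu(x)|\le C$.

Let $B=B(x,\rho)$. Take a radially decreasing function $0\le\zeta\le1$ that is $C/\rho$-Lipschitz, equal to $1$ on $\frac14B$, and supported in $\frac12B$. By antisymmetry,
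$$\Bigl|\int\zeta\,T(\mu|_B)\,d\mu\Bigr|=\frac12\Bigl|\iint_{B\times B}K(y-z)(\zeta(y)-\zeta(z))\,d\mu^2\Bigr|\le\frac{C\mu(B)^2}{\rho}\le C\int\zeta\,d\mu.$$
On $\frac12B$ we have $T(\mu|_{\C\setminus B})=T_\rho\mu(x)+O(1)$. Hence $T_*\mu(x)$ is at most $C$ plus the centred maximal function of $T\mu$ with respect to $\mu$. That maximal operator is bounded in $L^2(\mu)$.
\end{proof}

If we dilate a measure by $t>0$ and multiply it by $t$, then $M\mu$ and $c_\mu$ are unchanged at corresponding points. The quantities $\|\mu\|$, $\E(\mu)$ and $c^2(\mu)$ are multiplied by $t$. We call the result, or any translate of it, a \emph{copy} of the measure.

\begin{prop}\label{build} Let $\beta_n\in\M$ be probability measures with $M\beta_n\le1$ and $\sum_n\E(\beta_n)<\infty$. Let $Y_n$ be independent random points with laws $\beta_n$, and let $\delta>0$. There is a random point $Z$ whose law $\mu$ has compact support and satisfies $M\mu\le2$ and $T_*\mu\in L^2(\mu)$. Moreover, almost surely,
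\begin{enumerate}
\item $\Theta_*(Z)=0$;
\item $\Theta^*(Z)\ge\delta/3$ if $M\beta_n(Y_n)>\delta$ for infinitely many $n$;
\item $c_\mu(Z)=\infty$ if $\sum_nc_{\beta_n}(Y_n)^2=\infty$.
\end{enumerate}
\end{prop}

\begin{proof} Put $Z_1=Y_1$. Suppose that $Z_{n-1}$ has law $\mu^{(n-1)}\in\M$, with density $f_{n-1}$. Take a grid of squares of small side $h=h_n$. If $Z_{n-1}$ lies in the square $Q$ with centre $z_Q$, set
$$Z_n=z_Q+\mu^{(n-1)}(Q)\,Y_n.$$
The law $\mu^{(n)}$ of $Z_n$ is a finite sum of copies $\beta_Q$ of $\beta_n$, of masses $\mu^{(n-1)}(Q)\le\|f_{n-1}\|_\infty h^2$. For small $h$, the copy $\beta_Q$ is supported within $h/20$ of $z_Q$. Thus $|Z_n-Z_{n-1}|\le2h_n$. The numbers $h_n$ will decrease very quickly. We let $Z=\lim Z_n$.

\emph{Growth.} A disc of radius $r<h/4$ meets at most one copy, so its $\mu^{(n)}$-measure is at most $r$. If $h/4\le r\le\sqrt h$, its measure is at most $C\|f_{n-1}\|_\infty r^2\le r$. If $r\ge\sqrt h$, its measure is at most $(1+2\sqrt h)r\sup M\mu^{(n-1)}$. So we can arrange that $M\mu^{(n)}\le2$ for all $n$.

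\emph{The transform.} As $h\to0$, we have
$$T\mu^{(n)}=T\beta_Q+T\mu^{(n-1)}(z_Q)+o(1)\quad\text{uniformly on }\supp\beta_Q.$$
Indeed, the squares within $\sqrt h$ of $Q$ contribute $O(\sqrt h)$ to $T\mu^{(n-1)}(z_Q)$, and also to $T\mu^{(n)}-T\beta_Q$. On the remaining squares, the smoothness of $K$ gives a total error $O(h\log\frac1h)$. Now $T\mu^{(n-1)}$ is continuous, and $\int T\beta_Q\,d\beta_Q=0$. Therefore
$$\E(\mu^{(n)})=\E(\mu^{(n-1)})+\E(\beta_n)+o(1).$$
We can thus keep $\E(\mu^{(n)})$ bounded. Smooth truncations of $T$ differ from the sharp ones by $O(1)$, and they pass to weak limits. So Lemma \ref{cotlar} gives $T_*\mu\in L^2(\mu)$.

\emph{The densities.} Require that $|Z-Z_n|\le h_n/16$ and $\|f_{n-1}\|_\infty h_n\le2^{-n}$. Then
$$\mu(B(Z,h_n/16))\le\mu^{(n)}(B(Z_n,h_n/4))\le2^{-n}h_n,$$
which proves (1).

If $M\beta_n(Y_n)>\delta$, there is a radius $r$ with $\beta_Q(B(Z_n,r))>\delta r$. Necessarily $\delta/(\pi\|f_n\|_\infty)\le r\le h_n/\delta$. Require also that $|Z-Z_n|\le\delta/(\pi\|f_n\|_\infty)$. Then $\mu(B(Z,3r))\ge\delta r$, and (2) follows.

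\emph{Curvature.} We have $c_{\beta_Q}(Z_n)=c_{\beta_n}(Y_n)$, and $f_n$ is bounded. So there are $\rho_n>0$ and a uniformly continuous function $0\le F_n\le c^2$, vanishing unless all three sides lie in $(\rho_n,h_n)$, such that
$$\iint F_n(Z_n,y,z)\,d\mu^{(n)}(y)d\mu^{(n)}(z)\ge c_{\beta_n}(Y_n)^2-2^{-n}.$$
Choose the later $h_k$ smaller than $\rho_n$, and so small that replacing $(Z_n,\mu^{(n)})$ by $(Z,\mu)$ changes this integral by at most $2^{-n}$. No two of the functions $F_n$ are non-zero at the same triple, so (3) follows on summing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}] We have shown that (c) implies (a), and also the statement on uniform rectifiability. A rectifiable $1$-dimensional measure has positive lower density almost everywhere, so (a) implies (b).

Suppose that (c) fails for some $\delta$. After passing to copies, we find for each $k$ a probability measure $\beta\in\M$ with
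$$M\beta\le1,\qquad\E(\beta)<2^{-k}\pi_k,\qquad\text{where }\pi_k=\beta(\{M\beta>\delta\}).$$
Form a sequence $\beta_n$ in which the $k$-th of these measures occurs $\lceil1/\pi_k\rceil$ times. Then $\sum\E(\beta_n)<\infty$. By the Borel--Cantelli lemma, almost surely $M\beta_n(Y_n)>\delta$ infinitely often. So the measure $\mu$ of Proposition \ref{build} has $\Theta_*=0$ and $\Theta^*\ge\delta/3$ almost everywhere.

Take $F$ and $h$ as in (F4), with both density conditions holding on $F$. The second condition gives $\Hh|_F\le C(\delta)\mu$, and in particular $\Hh(F)<\infty$. The first then shows that $F$ is purely unrectifiable, because a rectifiable set has positive lower density at almost all of its points. The measure $h\mu|_F$ is non-zero and $1$-dimensional. It has zero lower density, and its transform is bounded off its support. Thus (b) fails, and we have the required counterexample.
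\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}] Condition (c) implies (d) by Proposition \ref{curv}. Conversely, (d) implies (c) by Proposition \ref{positive}, applied to the Cauchy kernel.

Assume (d). If $M\mu$ is bounded and $T$ is bounded in $L^2(\mu)$, then (\ref{moll}) and Fatou's lemma give $c^2(\mu|_Q)\le C(\mu)\mu(Q)$ for every square $Q$. So (a) follows from (F3). In the same way, each measure admissible for $\gamma_K(E)$ has $c^2(\mu)\le C\|\mu\|$. By (F1), $\gamma_K\le C\gamma$, and this gives (b).

Now assume that (d) fails. For each $k$, take $\beta\in\M$ with $\E(\beta)<2^{-k}c^2(\beta)$. Multiply $\beta$ by a small constant so that $U_\beta\le1$, and pass to a copy of mass one. Repeat this measure $\lceil1/c^2(\beta)\rceil$ times in the sequence $\beta_n$. Then $\sum\E(\beta_n)<\infty$.

The independent variables $c_{\beta_n}(Y_n)^2$ lie in $[0,1]$, and their expectations have infinite sum. So their sum diverges almost surely. Hence the measure of Proposition \ref{build} has $c_\mu=\infty$ almost everywhere. Take $F\subset\{c_\mu=\infty\}$ as in (F4). Then $\gamma_K(F)>0$, while $\gamma(F)=0$ by (F1). Also, $T$ is bounded in $L^2(\mu|_F)$, whereas the Cauchy transform is not, by (F1) and (F3). So both (a) and (b) fail.

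Condition (c) contains condition (c) of Theorem \ref{thm1}, so these kernels have property $(*)$. Openness follows as in \cite{CMT1}. If $K'$ is a second kernel, then Lemma \ref{factor} gives
$$\bigl|\E_K(\mu)^{1/2}-\E_{K'}(\mu)^{1/2}\bigr|\le C\|\Omega-\Omega'\|_{C^3}\,c^2(\mu)^{1/2}.$$
Thus (d) is stable under small perturbations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}] The first assertion follows from Proposition \ref{positive} and Theorem \ref{thm2}.

Let $K$ be real, and suppose that $\{K>1\}=\{re^{i\vartheta}:0<r<\Omega(\vartheta)\}$ is convex. This set omits the origin, so after a rotation we may assume that $\Omega\ge0$ on $[0,\pi]$. By Lemma \ref{factor}, it suffices to check that $q\ge0$ when $0\le\vartheta_1<\vartheta_2<\vartheta_3<\pi$.

The denominator in (\ref{qdef}) is then positive. The numerator is twice the signed area of the triangle with vertices $P_k=\Omega(\vartheta_k)e^{i\vartheta_k}$. If $P_1$ or $P_3$ is zero, the numerator has no negative term. Otherwise, convexity places $P_2$ on or beyond the chord $[P_1,P_3]$, and the area is again non-negative.
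\end{proof}

\section{Counting revolutions}

We end with two applications concerning the winding number of $\Omega$.

First, \emph{for every odd $k$ there is a nowhere vanishing kernel that makes $k$ revolutions and controls the Cauchy transform.} Fix $0<b<\pi/2$. Let $\Omega_0(\vartheta)=\exp(-1/(b^2-\vartheta^2))$ for $|\vartheta|<b$, and let $\Omega_0=0$ on the rest of $[-\frac\pi2,\frac\pi2]$. Since $(1/\Omega_0)''+1/\Omega_0>0$ on $(-b,b)$, the set $\{K_0>1\}$ is convex. So Theorem \ref{thm3} applies to $K_0$, which is supported in a double cone as narrow as we please.

Choose a nowhere vanishing $\Omega_1$ with winding number $k$ and with $\Re\Omega_1>0$ on $[-b,b]$. For $\eps>0$, the function $\Omega_0+\eps\Omega_1$ has no zeros and has winding number $k$. When $\eps$ is small, its kernel satisfies the conditions of Theorem \ref{thm2}, by openness.

Second, \emph{let $K(z)=\omega(\bar z/z)/z$, where $\omega$ is holomorphic in the unit disc and smooth up to the boundary. If $\omega$ has a zero in the open disc, then $K$ fails $(*)$.} The monomials $\omega$ give the planar examples of \cite{JN,MP}.

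Let $\omega(a)=0$. The real-linear change of variables $z\mapsto z+\bar a\bar z$ replaces $\omega(\zeta)$ by $(1+\bar a\zeta)^{-1}\omega\bigl(\frac{\zeta+a}{1+\bar a\zeta}\bigr)$, and it does not affect $(*)$. So we may assume that $a=0$. Then $\int_0^{2\pi}\Omega(\vartheta)e^{\pm i\vartheta}d\vartheta=0$.

For $|w|<1$, the distance from $w$ to the unit circle in the direction $\vartheta$ is $-\Re(\bar we^{i\vartheta})$ plus a $\pi$-periodic function. If $\mu$ is area measure on the unit disc, polar coordinates about $w$ therefore give
$$T\mu(w)=\int_0^{2\pi}\Omega(\vartheta)\,\Re(\bar we^{i\vartheta})\,d\vartheta=0.$$
Thus $\E(\mu)=0$, and condition (c) of Theorem \ref{thm1} fails.

\end{document}
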